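\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Pro}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Toep}{Toep}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\def\bE{\bar{\mathbb{E}}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cK{\mathcal{K}}
\def\cH{\mathcal{H}}
\def\cP{\mathcal{P}}
\def\tT{\mathtt{T}}
\def\ep{\varepsilon}
\def\F{\mathrm{F}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{con}{Condition}
\newtheorem{proc}{Procedure}
\newtheorem{rem}{Remark}

\title{\textbf{\Large The Exact Dimension Limit for Discovering Granger Causality\\ in Dense Vector Autoregressive Models}}
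\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines how large a Gaussian vector autoregression can be if its Granger-causal network is to be discovered without any sparsity assumption. Under a mild bound on the spectral density, the answer is governed by the \emph{root density}: the sum of the Poisson kernels of the characteristic roots, divided by the sample size. When this function stays below one, a new generalized least squares estimator gives asymptotically normal $t$-statistics for all coefficients. A multiple test based on them controls the directional false discovery rate under any cross-sectional dependence. When the function exceeds one at some frequency, no test can detect even a coefficient of constant size, uniformly over the models with that limiting density. In particular, with $N$ variables, $K$ lags, $T$ observations and roots of modulus at most $\rho$, root-$T$ inference is possible if $\lim KN/T<(1-\rho)/(1+\rho)$, and is impossible if the inequality is reversed.
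\end{abstract}

\section{Introduction}

Which of many time series help to predict which others? Since Granger (1969), this question has been answered by testing the coefficients of a vector autoregressive (VAR) model. The systems now studied in economics, finance and neuroscience often have a number of variables comparable to the number of observations. For a regression with strictly exogenous regressors and Gaussian errors this causes no difficulty, because the $t$-test is exact whenever there are fewer regressors than observations. We ask what replaces this rule in a VAR.

\subsection{Network Granger causality}

Let the $N$-dimensional series $y_t$ follow
\[
y_t=\Phi_1y_{t-1}+\dots+\Phi_Ky_{t-K}+u_t,\qquad t=1,\dots,T.
\]
The Granger-causal network has an arrow from variable $j$ to variable $i\ne j$ when the $(i,j)$th entry of some $\Phi_k$ is nonzero. Discovering it is a multiple testing problem over the $KN^2$ coefficients.

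Uematsu and Yamagata (2025) develop procedures for this problem that control the false discovery rate (FDR), using the debiased lasso. See also Chaudhry et al.\ (2017), Hecq et al.\ (2023) and Deshpande et al.\ (2023). These methods allow $N>T$, but require sparse coefficients. Uematsu and Yamagata also need an approximately sparse precision matrix of the regressors. Sparsity is hard to verify, and economic data often give it little support (Giannone et al., 2021). Moreover, many applications have $N<T$. The two datasets of Uematsu and Yamagata have $N/T$ near $0.5$ and $0.4$, so one may hope to dispense with sparsity altogether.

\subsection{Granger causality tests with many regressors}

Least squares does not fulfill this hope. Its bias grows linearly with the dimension (Nicholls and Pope, 1988; Abadir et al., 1999), and can match the standard error when $N$ is only of order $\sqrt T$. For adaptively collected regressors, the asymptotic normality result of Lin et al.\ (2023) likewise requires a dimension below $\sqrt T$. See also Lahiry and Tieplova (2026) for resolvent methods in high-dimensional time series regression.

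The closest earlier work is Mikusheva and S{\o}lvsten (2023). They show that least squares can be inconsistent when the number of regressors is proportional to $T$. They trace the bias to the off-diagonal sums of the residual projection, and remove it with an oblique projection for which those sums vanish. Their results treat errors that affect the regressors for finitely many periods. They remark that the results extend to rapidly decaying feedback, as in an autoregression, but do not present the extension. To our knowledge, the range of dimensions in which inference on a VAR coefficient is possible has not been determined.

\subsection{Discovering the network up to the dimension limit}

We find this range. Let $\lambda_1,\dots,\lambda_{KN}$ be the eigenvalues of the companion matrix, and define the \emph{root density}
\begin{equation}\label{tau}
\tau(\theta)=\frac1T\sum_{l=1}^{KN}P_{\lambda_l}(\theta),\qquad
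P_\lambda(\theta)=\frac{1-|\lambda|^2}{|1-\lambda e^{-\mathrm i\theta}|^2},\qquad \theta\in[-\pi,\pi].
\end{equation}
Its average is $KN/T$, and $\tau(\theta)$ is the number of regressors per observation at frequency $\theta$. We prove that the classical rule must hold \emph{at every frequency}.

If $\max\tau$ is bounded away from one from below, we construct $t$-statistics that are standard normal far into the tails (Theorem \ref{thm:t}). They yield directional FDR control with a power guarantee (Theorem \ref{thm:fdr}). Neither the coefficients nor any covariance or precision matrix need be sparse. Conversely, for every limiting distribution of the roots with $\max\tau>1$, we exhibit models in which a coefficient of constant size cannot be told apart from zero (Theorem \ref{thm:low}). For roots of modulus at most $\rho$, the limit on $KN/T$ is exactly $(1-\rho)/(1+\rho)$ (Corollary \ref{cor}).

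The idea of annihilating off-diagonal sums is due to Mikusheva and S{\o}lvsten. We annihilate a growing number of them through one concave program, and solve its population version in closed form. This is what allows the estimator to reach the limit. The analysis uses tools of Haagerup and Thorbj{\o}rnsen (2005) and Bandeira et al.\ (2023). The form of the criterion recalls the density conditions of Landau (1967) for sampling and interpolation.

\subsection{Organization and notation}

Section \ref{sec:model} sets up the model. Section \ref{sec:method} describes the estimator and the multiple test. Section \ref{sec:theory} states the theory, and Section \ref{sec:concl} concludes. The Supplementary Material contains all proofs.

\textbf{Notation.} We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_\F$ for the Frobenius norm, and $\preceq$ for the semidefinite order. The symbol $\lesssim$ hides a constant factor, and $\asymp$ means $\lesssim$ in both directions. The standard normal upper tail is $Q(t)$, and $e_j$ is the $j$th basis vector. For a function on $[-\pi,\pi]$, $\int$ denotes its average, and $\Toep(h)$ is the matrix with $(t,s)$th entry $\int h(\theta)e^{\mathrm i(t-s)\theta}$. The $T\times T$ matrix $S_k$ has $(t,s)$th entry $1\{t-s=k\}$.

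\section{Model}\label{sec:model}

Put $p=KN$, $x_t=(y_{t-1}',\dots,y_{t-K}')'$ and $\Phi=(\Phi_1,\dots,\Phi_K)=(\phi_{ij})$, so that $y_t=\Phi x_t+u_t$. We observe $y_{1-K},\dots,y_T$, and $K$ is known. Let $X$ be the $T\times p$ matrix with rows $x_t'$. Let $Y_i,U_i\in\mathbb R^T$ collect $y_{it}$ and $u_{it}$ over $t$.

Denote the companion matrix by $A$, and call its eigenvalues the roots. Let $\Sigma_x=\E x_tx_t'$, $\Omega=\Sigma_x^{-1}$, $\omega_j^2=\Omega_{jj}$ and $\sigma_i^2=\E u_{it}^2$. In fixed dimension, the efficient standard error for $\phi_{ij}$ is $\sigma_i\omega_j/\sqrt T$, which will be our benchmark. The standardized spectral density of the regressors is
\[
f(\theta)=\sum_{k\in\mathbb Z}\Omega^{1/2}\E[x_{t+k}x_t']\,\Omega^{1/2}e^{-\mathrm ik\theta}.
\]
Lemma \ref{lem:spec} shows that $\tr f=T\tau$ and $\E[X\Omega X']/T=\Toep(\tau)$. Thus $\Toep(\tau)$ is a population version of the hat matrix, and it depends on the model only through the roots. We write $\tau_{\max}=\max_\theta\tau(\theta)$. All parameters may vary with $T$.

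\section{Inferential Methodology}\label{sec:method}

\subsection{Balanced least squares estimator}

Let the columns of $X_\perp$ be an orthonormal basis of the orthogonal complement of the column space of $X$. Set $J=\lfloor T^{1/5}\rfloor$. Among symmetric matrices $B=\sum_{|k|\le J}b_kS_k$ with $X_\perp'BX_\perp\succ0$, let
\begin{equation}\label{prog}
\hat B=\arg\max_B\ \{\log\det(X_\perp'BX_\perp)-\tr B\}.
\end{equation}
This is a concave program in $J+1$ variables, and one solution serves all $N$ equations. Its determinant term is familiar from restricted maximum likelihood (Patterson and Thompson, 1971). Define
\[
\hat G=(X'\hat B^{-1}X/T)^{-1},\qquad \hat V=\hat B^{-1}X\hat G/\sqrt T,\qquad
\hat M=X_\perp(X_\perp'\hat BX_\perp)^{-1}X_\perp',
\]
and let $\hat v_j=\hat Ve_j$. The \emph{balanced least squares} estimator is generalized least squares with working covariance $\hat B$:
\[
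\hat\phi_{ij}=\hat v_j'Y_i/\sqrt T,\qquad\text{so that}\qquad\sqrt T(\hat\phi_{ij}-\phi_{ij})=\hat v_j'U_i .
\]

The errors are serially uncorrelated, so the purpose of the weighting is to remove bias. A shock moves the regressors $k$ periods later, and this contributes a bias proportional to $\tr(\hat MS_k)$. For ordinary least squares these traces can be of order $p$. The first-order conditions of \eqref{prog} are $\tr(\hat MS_k)=T\,1\{k=0\}$ for $|k|\le J$, which eliminate them.

\subsection{Multiple test}

Feedback also affects the variance. With $\hat r_i=\hat MY_i$, define
\[
\hat\sigma_i^2=\frac{Y_i'\hat MY_i}{T},\qquad
\hat h^{\pm}_{ij}=\Big(\frac{\hat r_i'S_{\pm k}\hat v_j}{\sqrt T}\Big)_{k=1}^J,\qquad
\hat W=\Big(\frac{\tr(\hat MS_{-k}\hat MS_l)}{T}\Big)_{k,l=1}^J .
\]
The $t$-statistic is
\[
\tT_{ij}=\frac{\sqrt T\hat\phi_{ij}}{\hat m_{ij}},\qquad
\hat m_{ij}^2=\hat\sigma_i^2\|\hat v_j\|^2+(\hat h_{ij}^+)'\hat W^{-1}\hat h^-_{ij}.
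\]
If any of these objects is undefined or $\hat m_{ij}^2\le0$, we set $\hat\phi_{ij}=0$ and $\hat m_{ij}=1$. This event will have negligible probability.

Let $\cH$ be a nonrandom set of $m$ index pairs, and fix a level $q\in(0,1)$. We apply the step-up rule of Benjamini and Yekutieli (2001).

\begin{proc}\label{proc}
\begin{enumerate}
\item With $\ell_m=\sum_{k=1}^m1/k$, define $t_k$ by $2Q(t_k)=qk/(m\ell_m)$ for $k=1,\dots,m$.
\item Find the largest $\hat k$ such that at least $\hat k$ pairs in $\cH$ have $|\tT_{ij}|\ge t_{\hat k}$.
\item Report $\hat{\mathcal D}=\{(i,j)\in\cH:|\tT_{ij}|\ge t_{\hat k}\}$ with the signs of $\hat\phi_{ij}$. If no $\hat k$ exists, report nothing.
\end{enumerate}
\end{proc}

The directional FDR of the procedure is
\[
\mathrm{dFDR}=\E\left[\frac{|\{(i,j)\in\hat{\mathcal D}:\sgn\hat\phi_{ij}\ne\sgn\phi_{ij}\}|}{\max(|\hat{\mathcal D}|,1)}\right].
\]

\section{Statistical Theory}\label{sec:theory}

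\begin{con}\label{c1}
The errors $u_t$ are i.i.d.\ $N(0,\Sigma_u)$ with $\Sigma_u\succ0$. All roots lie in the open unit disc, and $y_t$ is stationary.
\end{con}
\begin{con}\label{c2}
$\max_\theta\|f(\theta)\|\le T^{1/6}$.
\end{con}
\begin{con}\label{c3}
$\tau_{\max}\le\bar\tau$ for some constant $\bar\tau<1$.
\end{con}

Condition \ref{c2} limits the persistence of linear combinations of the regressors. It holds for large $T$ if $K$ is fixed and the spectral density of $y_t$ has eigenvalues bounded above and away from zero, the usual setting following Basu and Michailidis (2015). It also permits growing $K$ and roots that approach the unit circle. All three conditions are invariant under nonsingular linear transformations of $y_t$. In particular, they do not bound the condition number of $\Sigma_u$, and common factors of any strength are allowed. The results under Conditions \ref{c1}--\ref{c3} are uniform over all models satisfying them with a given $\bar\tau$.

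\subsection{Theory for the balanced least squares estimator}

\begin{prop}[Limit of the weights]\label{prop}
Under Conditions \ref{c1}--\ref{c3}, for every $D>0$, with probability $1-O(T^{-D})$ the program \eqref{prog} has a unique solution, and
\[
\|\hat B-\Toep(1-\tau)\|\le T^{-5/8}.
\]
\end{prop}

The working covariance therefore has spectral density $1-\tau(\theta)$. This is the fraction of degrees of freedom left at frequency $\theta$, and Condition \ref{c3} keeps it positive.

\begin{thm}[Normal approximation of the $t$-statistics]\label{thm:t}
Assume Conditions \ref{c1}--\ref{c3}, and put $\tT^\circ_{ij}=\sqrt T(\hat\phi_{ij}-\phi_{ij})/\hat m_{ij}$.
\begin{enumerate}
\item[(a)] For every constant $c>0$ and either choice of sign,
\[
\max_{i,j}\ \sup_{0\le t\le c\sqrt{\log T}}\left|\frac{\Pro(\pm\tT_{ij}^\circ\ge t)}{Q(t)}-1\right|=O(T^{-1/10}).
\]
\item[(b)] There are nonrandom numbers $\nu_{ij}$ with
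\[
1\le\nu_{ij}\le\frac{1+\tau_{\max}}{1-\tau_{\max}}
\]
such that, for every $D>0$, $\max_{i,j}|\hat m_{ij}^2/(\sigma_i^2\omega_j^2)-\nu_{ij}|\le T^{-1/8}$ with probability $1-O(T^{-D})$.
\end{enumerate}
\end{thm}

Every coefficient thus has a confidence interval of asymptotically exact coverage and length of order $\sigma_i\omega_j/\sqrt T$. If $\tau_{\max}\to0$, the variance equals the fixed-dimension benchmark in the limit. This is the case whenever $p=o(T)$ and the roots stay away from the unit circle.

\subsection{Theory for the multiple testing}

\begin{thm}[FDR control and power guarantee]\label{thm:fdr}
Under Conditions \ref{c1}--\ref{c3}, Procedure \ref{proc} satisfies $\mathrm{dFDR}\le q+O(T^{-1/10})$. If $m\to\infty$ and $\eta>0$ is fixed, then every $(i,j)\in\cH$ with
\[
\frac{|\phi_{ij}|}{\sigma_i\omega_j}\ge(1+\eta)\sqrt{\frac{1+\bar\tau}{1-\bar\tau}\cdot\frac{2\log m}{T}}
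\]
is reported with the correct sign with probability tending to one, uniformly over such pairs.
\end{thm}

The theorem places no restriction on the correlations among the statistics or on the number of arrows in the network.

\subsection{Theory for the dimension limit}

We now show that Condition \ref{c3} is needed by every method, whatever the distribution of the roots. Here $\phi_{12}$ is the coefficient of $y_{2,t-1}$ in the first equation.

\begin{thm}[Impossibility]\label{thm:low}
Fix $K\ge1$, $\rho\in(0,1)$ and a probability measure $\mu$ on $\{|\lambda|\le\rho\}$ that is invariant under conjugation. Suppose that $p/T\to\gamma\in(0,\infty)$ and that
\[
\tau_\mu(\theta):=\gamma\int P_\lambda(\theta)\,\mu(\mathrm d\lambda)>1\quad\text{for some }\theta .
\]
Then there are classes $\cP_0,\cP_1$ of VAR($K$) models, depending on $T$, with the following properties for large $T$. All their members satisfy Conditions \ref{c1} and \ref{c2}. Uniformly over both classes, $\max_\theta|\tau-\tau_\mu|\to0$ and $\sigma_1\omega_2\lesssim1$. In $\cP_0$, variable 2 is not Granger-causal for variable 1. Finally,
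\begin{equation}\label{risk}
\inf_{\psi}\Big\{\sup_{\cP_0}\E\psi+\sup_{\cP_1}\E(1-\psi)\Big\}\to1,
\end{equation}
where the infimum is over all tests. The classes can be chosen to satisfy either one of the following:
\begin{enumerate}
\item[(a)] $|\phi_{12}|\ge c$ throughout $\cP_1$, for a constant $c>0$;
\item[(b)] all roots have modulus at most $\rho$, and $|\phi_{12}|\ge T^{-1/2+\eta}$ throughout $\cP_1$, for a constant $\eta>0$.
\end{enumerate}
\end{thm}

Theorems \ref{thm:t} and \ref{thm:low}(a) form a dichotomy for the models whose root density converges uniformly to $\tau_\mu$. If $\max\tau_\mu<1$, root-$T$ normal inference is available. If $\max\tau_\mu>1$, even uniformly consistent estimation is impossible. The critical ratio is
\[
\gamma^*(\mu)=1\Big/\max_\theta\int P_\lambda(\theta)\,\mu(\mathrm d\lambda).
\]
It equals one when $\mu$ is rotation invariant, and it falls as the roots cluster around a frequency. Since $P_\lambda\le(1+\rho)/(1-\rho)=P_\rho(0)$ for $|\lambda|\le\rho$, Theorem \ref{thm:t} and Theorem \ref{thm:low}(b) with $\mu$ the point mass at $\rho$ give the following.

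\begin{cor}[Exact dimension limit]\label{cor}
Fix $K$ and $\rho\in(0,1)$, and let $KN/T\to\gamma<\infty$. Consider all models that satisfy Conditions \ref{c1} and \ref{c2} and whose roots have modulus at most $\rho$.
\begin{enumerate}
\item[(a)] If $\gamma<(1-\rho)/(1+\rho)$, Theorems \ref{thm:t} and \ref{thm:fdr} hold uniformly over these models.
\item[(b)] If $\gamma>(1-\rho)/(1+\rho)$, no estimator has error $O_p(\sigma_1\omega_2/\sqrt T)$ for $\phi_{12}$ uniformly over these models.
\end{enumerate}
\end{cor}

\begin{rem}
For $\rho=0.5$ the limit is three observations per regressor, and for $\rho=0.8$ it is nine. Theorem \ref{thm:low} is a worst-case statement for a given root distribution. Its models have large coefficients and nearly singular $\Sigma_u$, which do no harm below the limit. Additional restrictions, such as sparsity, can permit larger dimensions.
\end{rem}

\section{Conclusion}\label{sec:concl}

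Without sparsity, uniform inference on Granger causality is possible when the root density is below one and impossible when it exceeds one. Balanced least squares works in the whole feasible range and supports FDR-controlled network discovery.

Several questions remain. (i) Our proofs use Gaussian errors and a zero mean; we have not treated other error distributions or deterministic terms. (ii) The boundary case $\max\tau_\mu=1$ is not covered, and we do not claim that $\nu_{ij}$ is the smallest possible variance factor. (iii) The results are asymptotic, and the finite-sample behavior of the procedure has yet to be studied.

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}\small
\item Abadir, K. M., K. Hadri, and E. Tzavalis (1999). The influence of VAR dimensions on estimator biases. \emph{Econometrica} 67, 163--181.
\item Bandeira, A. S., M. T. Boedihardjo, and R. van Handel (2023). Matrix concentration inequalities and free probability. \emph{Inventiones Mathematicae} 234, 419--487. arXiv:2108.06312.
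\item Basu, S. and G. Michailidis (2015). Regularized estimation in sparse high-dimensional time series models. \emph{Annals of Statistics} 43, 1535--1567.
\item Benjamini, Y. and D. Yekutieli (2001). The control of the false discovery rate in multiple testing under dependency. \emph{Annals of Statistics} 29, 1165--1188.
\item Chaudhry, A., P. Xu, and Q. Gu (2017). Uncertainty assessment and false discovery rate control in high-dimensional Granger causal inference. \emph{ICML}.
\item Chen, L. H. Y., X. Fang, and Q.-M. Shao (2013). From Stein identities to moderate deviations. \emph{Annals of Probability} 41, 262--293.
\item Deshpande, Y., A. Javanmard, and M. Mehrabi (2023). Online debiasing for adaptively collected high-dimensional data with applications to time series analysis. \emph{Journal of the American Statistical Association} 118, 1126--1139.
\item Giannone, D., M. Lenza, and G. E. Primiceri (2021). Economic predictions with big data: The illusion of sparsity. \emph{Econometrica} 89, 2409--2437.
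\item Granger, C. W. J. (1969). Investigating causal relations by econometric models and cross-spectral methods. \emph{Econometrica} 37, 424--438.
\item Haagerup, U. and S. Thorbj{\o}rnsen (2005). A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. \emph{Annals of Mathematics} 162, 711--775.
\item Hecq, A., L. Margaritella, and S. Smeekes (2023). Granger causality testing in high-dimensional VARs: A post-double-selection procedure. \emph{Journal of Financial Econometrics} 21, 915--958.
\item Lahiry, S. and D. Tieplova (2026). Inference in high-dimensional time series regression models. arXiv:2611.39476.
\item Landau, H. J. (1967). Necessary density conditions for sampling and interpolation of certain entire functions. \emph{Acta Mathematica} 117, 37--52.
\item Lin, L., M. Ying, S. Ghosh, K. Khamaru, and C.-H. Zhang (2023). Statistical limits of adaptive linear models: Low-dimensional estimation and inference. \emph{NeurIPS}. arXiv:2310.00532.
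\item Mikusheva, A. and M. S{\o}lvsten (2023). Linear regression with weak exogeneity. arXiv:2308.08958.
\item Nicholls, D. F. and A. L. Pope (1988). Bias in the estimation of multivariate autoregressions. \emph{Australian Journal of Statistics} 30A, 296--309.
\item Patterson, H. D. and R. Thompson (1971). Recovery of inter-block information when block sizes are unequal. \emph{Biometrika} 58, 545--554.
\item Pisier, G. (1986). Probabilistic methods in the geometry of Banach spaces. \emph{Lecture Notes in Mathematics} 1206, 167--241.
\item Uematsu, Y. and T. Yamagata (2025). Discovering the network Granger causality in large vector autoregressive models. \emph{Journal of the American Statistical Association}. arXiv:2303.15158.
\end{list}

\newpage
\appendix
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\begin{center}{\Large Supplementary Material}\end{center}

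\section{Proofs of Theorems}

A quantity is \emph{negligible} if it is $O(T^{-D})$ for every $D$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $\xi\prec\zeta$, or $\xi=O_\prec(\zeta)$, if for each $\eta>0$ we have $|\xi|\le T^\eta\zeta$ w.o.p., uniformly in the model and in all indices. Such bounds survive unions over polynomially many events. Matrix error terms are measured in operator norm.

\subsection{Setting for Theorem \ref{thm:t}, Proposition \ref{prop} and Lemmas \ref{lem:mean}--\ref{lem:fluct}}

Put $\kappa=T^{1/6}$ and $\ep=\kappa/T$. Condition \ref{c3} implies $p\le\bar\tau T$. Fix $(i,j)$. Replacing $X$ by $X\Omega^{1/2}$ does not change $\hat B$, $\hat M$ or $\hat W$, and $\hat v_j$ equals $\omega_j$ times the new $\hat V$ applied to the unit vector $a=\Omega^{1/2}e_j/\omega_j$. Measuring in units of $\sigma_i\omega_j$, we may therefore assume $\Sigma_x=I$ and $\sigma_i=1$, and use $a$ in place of $e_j$. Write $u=U_i$.

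Gaussian regression of $X$ on $u$ gives
\begin{equation}\label{decomp}
X=X^\circ+\sum_{k=1}^{T-1}S_ku\,\alpha_k',\qquad \alpha_k=\Cov(x_t,u_{i,t-k})=A^{k-1}\alpha_1,
\end{equation}
with $X^\circ$ independent of $u$. Since $\|\alpha_1\|\le1$, Lemma \ref{lem:spec}(b) shows that $\sum_k\|\alpha_k\|\lesssim\kappa$ and that $\sum_{k>J}\|\alpha_k\|$ is negligible. Let $c_k=\alpha_k'a$ and $C=\sum_{k\ge1}c_kS_k$. Then $\sum_kc_k^2\le\Var(a'x_t)=1$, and so $\sum_k|c_k|\lesssim\sqrt J$.

Define the linear maps
\[
\cS(Z)=\E[X'ZX]/T,\qquad \cT(Z)=\E[XZX']/T,\qquad\Psi=\cT\circ\cS,\qquad\cK=\sum_{n\ge0}\Psi^n .
\]
The first two preserve the semidefinite order and are adjoint to each other in the Frobenius inner product. They satisfy $\cS(I)=I$ and $\cT(I)=\Toep(\tau)$. By Cauchy--Schwarz, $\|\cS(Z)\|\le\|Z\|$ and $\|\cT(Z)\|\le\tau_{\max}\|Z\|$. Hence the series for $\cK$ converges.

Let $B_*=I-\cT(I)$, so that $(1-\bar\tau)I\preceq B_*\preceq I$. Set
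\[
H=\begin{pmatrix}B_*&X/\sqrt T\\X'/\sqrt T&0\end{pmatrix},\qquad
R=H^{-1}=\begin{pmatrix}M&V\\V'&-G\end{pmatrix},\qquad v=Va .
\]
By block inversion, $M,V,G$ are the matrices $\hat M,\hat V,\hat G$ with $B_*$ in place of $\hat B$. Define
\[
h(Z)=\frac{u'MZv}{\sqrt T},\qquad F=u'v,\qquad \nu=a'\cS(\cK(I))a+\frac{\tr\{C\cK(C)\}}T .
\]

Represent $(X,u)$ as a linear function of a standard Gaussian vector $g$ whose first $T$ coordinates are $u$. The symbols $\nabla$ and $\dv$ refer to these $T$ coordinates only. Write $H=\diag(B_*,0)+\sum_rg_rH_r$. Lemma \ref{lem:spec}(a) gives
\begin{equation}\label{param}
\sum_rH_r^2\preceq I,\qquad\sum_r\{\tr(H_rZ)\}^2\le2\ep\|Z\|_\F^2\quad\text{for all }Z .
\end{equation}

By Lemma \ref{lem:sv}, w.o.p.\ the singular values of $X/\sqrt T$ lie between two positive constants, and $\|u\|\le2\sqrt T$. Take a Lipschitz function $\chi\in[0,1]$ of the extreme singular values and of $\|u\|$ that equals one on this event and vanishes when its bounds fail by a factor of two. It is even in $g$. On its support, $\|R\|\lesssim1$ and the eigenvalues of $G$ are of order one. Put $\bE\xi=\E[\chi\xi]/\E\chi$, and let $\bar\Pro$ be the corresponding probability.

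Every function to which we apply $\bE$ is polynomially bounded in $T$ on the support of $\chi$, together with its derivatives. The gradient of $\chi$ is polynomially bounded and vanishes w.o.p. Consequently, Gaussian integration by parts holds under $\bE$ up to negligible errors, and $\bE$ preserves bounds of the form $\prec$.

\subsection{Proof of Theorem \ref{thm:t}}

\begin{proof}
\emph{Step 1: Bounds on $\nu$.} For $n\ge1$ we have $\Psi^n(Z)=\E[\Xi Z\Xi']$. Here $\Xi$ is a product of $n$ independent copies of $X_1X_2'/T$, and $X_1,X_2$ are independent copies of $X$. As $\Xi'$ has the same law as $\Xi$, Cauchy--Schwarz yields
\[
|\tr\{C\Psi^n(C)\}|=|\E\tr(\Xi'C\,\Xi C)|\le\E\|\Xi C\|_\F^2=\tr\{C'\Psi^n(I)C\}\le T\,a'\cS(\Psi^n(I))a .
\]
The last step uses $Xa=X^\circ a+Cu$ and $\Psi^n(I)\succeq0$. The $n$th term of $\nu$ thus lies in $[0,2\tau_{\max}^n]$. The term $n=0$ equals one, because $\tr C^2=0$. Therefore $1\le\nu\le(1+\tau_{\max})/(1-\tau_{\max})$.

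\emph{Step 2: Tails of $\tilde F=F/\sqrt\nu$.} We use Stein's method in the manner of Chen et al.\ (2013). Let $\bar t$ be a constant multiple of $\sqrt{\log T}$ and $\delta=T^{-1/8}$. For $t\in[0,\bar t]$, let
\[
\varphi(x)=\sqrt{2\pi}\,e^{x^2/2}\{1-Q(\min(x,t))\}\,Q(\max(x,t)),
\]
which solves $\varphi'(x)-x\varphi(x)=Q(t)-1\{x>t\}$. Since $Q(x)\asymp e^{-x^2/2}/(1+x)$ for $x\ge0$,
\[
|\varphi(x)|+|\varphi'(x)|\lesssim Q(t)+(1+x)e^{x^2/2}Q(t)1\{0<x\le t\}+1\{x>t\},
\]
and both functions are bounded by an absolute constant. Integration by parts in $u$ gives, up to a negligible error,
\[
\bE[\tilde F\varphi(\tilde F)]=\nu^{-1/2}\bE[(\dv v)\varphi(\tilde F)]+\nu^{-1}\bE[(v'\nabla F)\varphi'(\tilde F)].
\]
The kink of $\varphi$ is harmless, because $\nabla F=0$ almost everywhere on $\{\tilde F=t\}$. By Lemma \ref{lem:fluct}(d), up to a negligible error,
\[
|\bar\Pro(\tilde F>t)-Q(t)|\lesssim\delta\,\bE[|\varphi(\tilde F)|+|\varphi'(\tilde F)|].
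\]
Let $r=\sup_{0\le s\le\bar t}\bar\Pro(\tilde F>s)/Q(s)$, which is finite. Then
\[
\bE[(1+\tilde F)e^{\tilde F^2/2}1\{0<\tilde F\le t\}]\le1+r\int_0^t(1+s+s^2)e^{s^2/2}Q(s)\,\mathrm ds\lesssim(1+r)(1+t^2).
\]
Since $1/Q(\bar t)$ is polynomial in $T$, we obtain $|\bar\Pro(\tilde F>t)/Q(t)-1|\lesssim\delta(1+r)\log T$. Taking the supremum over $t$ shows that $r=O(1)$. Hence $\Pro(\tilde F>t)/Q(t)=1+O(\delta\log T)$ uniformly on $[0,\bar t]$. Replacing $a$ by $-a$ gives the same for $-\tilde F$.

\emph{Step 3: The feasible statistic.} By Proposition \ref{prop} and the resolvent identity, w.o.p.\ $\hat M-M$ and $\hat V-V$ are $O(T^{-5/8})$. The normalized estimation error $u'\hat Va$ is therefore $F+O(T^{-1/8})$.

Let $W$ and $h^\pm=(h(S_{\pm k}))_{k=1}^J$ be the versions of $\hat W$ and $\hat h^\pm_{ij}$ at $B_*$. Since $\hat MY_i=\hat Mu$, we have $\|\hat h_{ij}^\pm-h^\pm\|\lesssim\sqrt JT^{-5/8}$. We also have $\|\hat W-W\|\lesssim T^{-5/8}$, because $\|\sum_{k=1}^Jd_kS_k\|_\F^2\le T\|d\|^2$.

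Let $c=(c_1,\dots,c_J)'$, and note that $\sqrt JT^{-1/4}\le T^{-3/20}$. Lemma \ref{lem:fluct}(a),(b) give $W\succeq I/2$ w.o.p., and
\[
\|h^--Wc\|\prec T^{-3/20},\qquad\|h^+\|\prec1,\qquad c'h^+=\tr(MCMC)/T+O_\prec(T^{-3/20}).
\]
With Lemma \ref{lem:fluct}(b),(c), this proves $\hat m_{ij}^2=\nu+O_\prec(T^{-3/20})$, and hence (b).

It follows that $\tT^\circ_{ij}=\{\tilde F+O(\delta)\}\{1+O(\delta)\}$ w.o.p. We have $Q(t+x)/Q(t)=1+O((1+t)|x|)$ whenever $t\ge0$ and $(1+t)|x|\le1$. Step 2 now gives (a); a perturbed threshold that is slightly negative is handled by the result for the opposite sign.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fdr}}

\begin{proof}
Since $m\le T^2$, we have $t_1\lesssim\sqrt{\log T}$. The procedure reports exactly $\hat k$ pairs. If it reports $(i,j)$ with the wrong sign, then $|\tT_{ij}^\circ|\ge|\tT_{ij}|\ge t_{\hat k}$. Let $k_{ij}=\min\{k:|\tT^\circ_{ij}|\ge t_k\}$, with $\min\emptyset=\infty$. A wrong sign then implies $k_{ij}\le\hat k$, so $\mathrm{dFDR}\le\sum_{\cH}\E[1/k_{ij}]$. Summation by parts and Theorem \ref{thm:t}(a) give
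\[
\E\frac1{k_{ij}}=\sum_{k=1}^{m-1}\frac{\Pro(|\tT^\circ_{ij}|\ge t_k)}{k(k+1)}+\frac{\Pro(|\tT^\circ_{ij}|\ge t_m)}m=\frac qm\{1+O(T^{-1/10})\}.
\]
This proves the first claim.

For the second, every pair with $|\tT_{ij}|\ge t_1$ is reported, and $t_1=\{1+o(1)\}\sqrt{2\log m}$. By Theorem \ref{thm:t}(b), w.o.p.\ $\sqrt T|\phi_{ij}|/\hat m_{ij}\ge(1+\eta/2)\sqrt{2\log m}$. The claim follows because $\tT^\circ_{ij}=O_p(1)$ uniformly.
\end{proof}

\subsection{Proof of Theorem \ref{thm:low}}

We build exogenous regressors that, given large random coefficients, hide a band of frequencies on which $\tau_\mu>1$. We then add an autoregressive feedback that changes the spectrum essentially only inside that band. Below, $L$ is the lag operator.

\begin{proof}
\emph{Step 1: The exogenous series.} The function $\tau_\mu$ is even and continuous. Choose $\theta_*\in(0,\pi)\setminus\{\pi/2\}$ with $\tau_*:=\tau_\mu(\theta_*)>1$. Let $n\asymp\log T$ be a multiple of $2K$, to be specified, and let $d=n^2$. Choose $d$ points $\lambda_l$ in $\{|\lambda|\le\rho\}$, closed under conjugation, whose empirical distribution converges to $\mu$. Put
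\[
a_0(z)=\prod_{l=1}^d(1-\lambda_lz),\qquad N_0=\Big\lfloor\frac{p-2n-K}{d+4n}\Big\rfloor .
\]
Let $\eta_{1t},\dots,\eta_{N_0t}$ be independent stationary Gaussian autoregressions with polynomial $a_0$ and unit innovation variance. Since $N_0d/T\to\gamma$, equicontinuity of the kernels gives
\begin{equation}\label{conv}
\max_\theta\Big|\frac{N_0}T\sum_{l=1}^dP_{\lambda_l}(\theta)-\tau_\mu(\theta)\Big|\to0 .
\end{equation}

\emph{Step 2: The series hide a band.} Let $Z_1$ have rows indexed by $t=1-4n,\dots,T$. Its row $t$ is the vector $(\eta_{r,t-k})_{r\le N_0,\,1\le k\le d}$, standardized to have identity covariance. Lemma \ref{lem:spec}(a) and \eqref{conv} give
\[
\E Z_1'Z_1=(T+4n)I,\qquad\E Z_1Z_1'=T\Toep(\tau_\mu)+o(T),\qquad\|\Cov(\operatorname{vec}Z_1)\|\lesssim d .
\]
The last bound holds because the spectral density is block diagonal and each block has trace $O(d)$.

Fix $\vartheta\in(1,\tau_*)$. Let the columns of $E$ be orthonormal eigenvectors of $\Toep(\tau_\mu)$ spanning its eigenvalues above $\vartheta$. The matrix $Z_2=Z_1'E$ satisfies
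\[
\E Z_2'Z_2\succeq\{\vartheta-o(1)\}TI,\qquad \E Z_2Z_2'\preceq(T+4n)I .
\]
By Lemma \ref{lem:sv}, w.o.p.\ $\|Z_1\|\lesssim\sqrt T$ and $\|Z_1'w\|\gtrsim\sqrt T\|w\|$ for all $w$ in the range of $E$. We work on this event.

Suppose that $Z_1'w=0$. Write $w=w_1+w_2$, with $w_1$ in the range of $E$ and $w_2$ orthogonal to it. Then $Z_1'w_1=-Z_1'w_2$, so $\|w\|\lesssim\|w_2\|$. Let $\hat w(\theta)=\sum_tw_te^{-\mathrm it\theta}$. As a Toeplitz matrix is a compression of a multiplication operator,
\[
(\tau_*-\vartheta)^2\|w_2\|^2\le\|\Toep(\tau_*-\tau_\mu)w\|^2\le\int(\tau_*-\tau_\mu)^2|\hat w|^2 .
\]
Hence $\|w\|^2\le c_1\int(\tau_*-\tau_\mu)^2|\hat w|^2$, where $c_1$ depends only on $\mu,\gamma,\rho,\theta_*$ and $\vartheta$. Take a small symmetric neighborhood $\mathcal I$ of $\{\pm\theta_*\}$ on which $c_1(\tau_*-\tau_\mu)^2\le1/2$ and $\cos\theta$ has constant sign and is bounded away from zero. Then
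\begin{equation}\label{unc}
Z_1'w=0\quad\Longrightarrow\quad\|w\|^2\lesssim\int1\{\theta\notin\mathcal I\}|\hat w|^2 .
\end{equation}

Define $\varpi(\theta)=1-(\cos\theta-\cos\theta_*)^2/4\in[0,1]$. There is $c_0>0$ with $\varpi\le e^{-c_0}$ outside $\mathcal I$. By the Fej\'er--Riesz theorem, $\varpi^n=|b(e^{\mathrm i\theta})|^2$ for a real polynomial $b(z)=\sum_{l=0}^{2n}b_lz^l$.

Let $Z$ have rows $(\eta_{r,t-k})_{r\le N_0,\,1\le k\le d+2n}$ for $t=1-2n,\dots,T$. Let $\Pi$ be the projection on the null space of $Z'$. If $Z'\zeta=0$, extend $\zeta$ by zero and put $w_t=\sum_lb_l\zeta_{t+l}$. Then $Z_1'w=0$ and $|\hat w|^2=\varpi^n|\hat\zeta|^2$. By \eqref{unc}, $\zeta'\Toep(\varpi^n)\zeta=\|w\|^2\lesssim e^{-c_0n}\|\zeta\|^2$. That is,
\begin{equation}\label{hide}
\|\Pi\Toep(\varpi^n)\Pi\|\lesssim e^{-c_0n}\quad\text{w.o.p.}
\end{equation}

\emph{Step 3: The feedback.} For $\delta>0$, factorize
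\[
1+\delta\varpi^n=|a_1(e^{\mathrm i\theta})|^2/\sigma^2,\qquad a_1(z)=1-\sum_{k=1}^{2n}\psi_kz^k,
\]
where $a_1$ is real and has no zero in the closed unit disc. Taking Fourier coefficients of the logarithm gives
\[
\log\sigma^2=-\int\log(1+\delta\varpi^n),\qquad\psi_1=-\int\log(1+\delta\varpi^n)\cos\theta .
\]
The reciprocals of the zeros of $a_1$, which we call the feedback roots, are the zeros of $1+\delta\varpi(z)^n$ in the unit disc. Here $\varpi$ is regarded as a Laurent polynomial in $z=e^{\mathrm i\theta}$. Note that $1-\varpi(\theta)\asymp(\theta-\theta_*)^2$ on $[0,\pi]$. The part of each integral outside $\mathcal I$ is at most $\delta e^{-c_0n}$.

For (a), take $n\sim(\log T)/c_0$ and $\delta=\exp(n^{1/3})$. The function $\log(1+\delta\varpi^n)$ is at most $n^{1/3}+1$, and is of that order within a small multiple of $n^{-1/3}$ of $\pm\theta_*$. Outside a large multiple of that distance, its integral is $o(1)$. Thus $\sigma^2\asymp1$ and $|\psi_1|\asymp1$. At a feedback root $z$, the number $\varpi(z)$ has modulus near one, and its argument is an odd multiple of $\pi/n$. Its distance from $[0,1]$ is therefore $\gtrsim1/n$. Since $\varpi$ maps the unit circle into $[0,1]$ and is Lipschitz near it, $1-|z|\gtrsim1/n$.

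For (b), define $c_2>0$ by $e^{c_2}=2\max_{\rho\le|z|\le1}|\varpi(z)|$. Take $n\sim(\log T)/(2c_2+c_0)$ and $\delta=e^{-c_2n}$. Every feedback root then has modulus less than $\rho$. Moreover $\sigma^2\asymp1$, and
\[
|\psi_1|\asymp\delta/\sqrt n=T^{-c_2/(2c_2+c_0)+o(1)},\qquad\text{where}\quad\frac{c_2}{2c_2+c_0}<\frac12 .
\]

In both cases $\sigma^2\le1$, the Poisson kernels of the feedback roots sum to $O(n^2)$, and
\begin{equation}\label{small}
\sqrt T\,\delta e^{-c_0n}\to0 .
\end{equation}

\emph{Step 4: The two classes.} For a real array $\beta$, let $\xi_t=\sum_{r\le N_0}\sum_{k=1}^{d+2n}\beta_{rk}\eta_{r,t-k}$. Let $\epsilon_t$ and $o_t$ be further independent standard Gaussian white noises. Define $s_t$ by
\[
s_t=\xi_t+\epsilon_t\quad(\text{null}),\qquad\qquad
s_t=\sum_{k=1}^{2n}\psi_ks_{t-k}+a_1(L)\xi_t+\sigma\epsilon_t\quad(\text{alternative}).
\]
These recursions use $d+4n$ lags of each $\eta_r$ and $2n$ lags of $s$. To write them as a VAR($K$), take the following variables:
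\begin{itemize}
\item $y_{1t}=s_t+o_t$ and $y_{2t}=s_t-o_t$;
\item the stored lags $s_{t-lK}$ for $1\le l<2n/K$;
\item each $\eta_{rt}$ and its stored lags $\eta_{r,t-lK}$ for $1\le l<(d+4n)/K$;
\item independent white noises that bring the total to $N$.
\end{itemize}
Each stored lag equals the $K$th lag of the preceding variable of its series. Add an independent $N(0,\iota^2)$ error to each of these identities, keeping all coefficients, so that $\Sigma_u\succ0$. Let $\cP_0$ and $\cP_1$ consist of the resulting null and alternative models as $\beta$ varies. The number $\iota>0$ is chosen in Step 5.

The companion matrix is block triangular after the change from $(y_1,y_2)$ to $(s,o)$. Its roots are $N_0$ copies of the $\lambda_l$, the feedback roots under the alternative, and $o(p)$ zeros. They do not depend on $\beta$ or $\iota$. With \eqref{conv}, this gives Condition \ref{c1}, the uniform convergence of $\tau$ to $\tau_\mu$, and the bound on the roots in (b). The $\eta$-blocks and the added white noises are independent autoregressions, each with $\tr f=O(n^2)$. Lemma \ref{lem:spec}(c) then gives $\|f\|\lesssim n^2$, and so Condition \ref{c2}.

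Under the null, the equation for $y_{1t}$ contains no lag of $y_2$. Under the alternative, $\phi_{12}=\psi_1/2$. In both cases $\sigma_1^2\le2$. The quantity $\omega_2^{-2}$ is the variance of $y_{2,t-1}$ given the other regressors. Conditioning also on the past shows that it is at least
\[
\Var(\sigma\epsilon_t-o_t\mid\sigma\epsilon_t+o_t)=4\sigma^2/(1+\sigma^2)\gtrsim1,
\]
with $\sigma=1$ under the null. Thus $\sigma_1\omega_2\lesssim1$.

\emph{Step 5: Indistinguishability.} Under both hypotheses, give $\beta$ the prior $N(0,\Lambda I)$. Reveal the entire paths of all shocks other than $\epsilon$, together with $s=(s_{1-2n},\dots,s_T)'$. The sample is a function of this information, and the function is the same under both hypotheses. The revealed shocks also have the same law under both.

Given these shocks and $\beta$, the vector $s$ is Gaussian. Its mean is $Z\beta$ plus $\iota$ times a vector not depending on $\iota$. Its covariance is $I$ under the null and $I+\Delta$ under the alternative, where
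\[
\Delta=\Toep\Big(\frac1{1+\delta\varpi^n}-1\Big),\qquad-\delta\Toep(\varpi^n)\preceq\Delta\preceq0 .
\]
For fixed $T$ and $\Lambda$, let $\iota\to0$. By dominated convergence, the conditional laws of $s$, averaged over $\beta$, converge in total variation to $N(0,\Sigma_0)$ and $N(0,\Sigma_0+\Delta)$, where $\Sigma_0=I+\Lambda ZZ'$. By Pinsker's inequality, the distance between these two laws is $\lesssim\|\Sigma_0^{-1/2}\Delta\Sigma_0^{-1/2}\|_\F$.

As $\Lambda\to\infty$, we have $\Sigma_0^{-1/2}\to\Pi$. By \eqref{hide} and \eqref{small}, w.o.p.\ $\|\Pi\Delta\Pi\|_\F\lesssim\sqrt T\delta e^{-c_0n}\to0$. Average over the revealed shocks. For each $T$ we can thus choose $\Lambda$ large, and then $\iota$ small, so that the total variation distance between the two mixtures tends to zero. The sum of the worst-case error probabilities is at least one minus this distance, which proves \eqref{risk}.
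\end{proof}

\section{Proof of Proposition \ref{prop}}

\begin{proof}
The lag-$k$ entry of $\Toep(\tau)$ is $\tr(A^{|k|})/T$. Let $B_0$ be $B_*$ with the lags beyond $J$ deleted, and let $M_0$ be the corresponding version of $M$. By Lemma \ref{lem:spec}(b), $B_0-B_*$ is negligible. So Lemma \ref{lem:fluct}(a) holds for $M_0$, with $1/3$ in place of $1/2$.

Let $\ell(B)$ be the objective in \eqref{prog}, and fix a small $\eta>0$. Consider symmetric matrices $D=\sum_{|k|\le J}d_kS_k$ on the sphere $\|d\|=\varrho:=T^{\eta-1}\kappa\sqrt J$. Then $\|D\|\le\sqrt{2J+1}\,\varrho=o(1)$. Since $\log(1+x)\le x-x^2/4$ for $|x|\le1/2$, w.o.p.\ on the whole sphere,
\begin{align*}
\ell(B_0+D)-\ell(B_0)&\le\tr\{(M_0-I)D\}-\tfrac14\tr(M_0DM_0D)\\
&\le O_\prec(\kappa\sqrt J)\varrho-T\varrho^2/12<0 .
\end{align*}
By concavity, $\ell$ attains its global maximum inside the sphere. The lower bound on $\tr(M_0DM_0D)$ also shows that $D\mapsto X_\perp'DX_\perp$ is injective. Hence $\ell$ is strictly concave and the maximizer is unique. We conclude that $\|\hat B-B_*\|\prec\kappa J/T\le T^{-19/30}$, and $19/30>5/8$.
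\end{proof}

\section{Lemmas and their Proofs}

\begin{lem}\label{lem:spec}
Let $x_{t+1}=Ax_t+w_t$ be a stationary centered Gaussian process with nonsingular covariance and stable $A$, where the $w_t$ are i.i.d.\ with possibly singular covariance. Standardize it so that $\E x_tx_t'=I$. Let $\kappa\ge\max_\theta\|f(\theta)\|$, and let the rows of $X$ be $n$ consecutive values.
\begin{enumerate}
\item[(a)] $\tr f=\sum_lP_{\lambda_l}$, where the $\lambda_l$ are the eigenvalues of $A$. Moreover, $\E X'X=nI$, $\E XX'=\Toep(\tr f)$ and $\Cov(\operatorname{vec}X)\preceq\kappa I$.
\item[(b)] $\|A^k\|\lesssim e^{-ck/\kappa}$ for an absolute constant $c>0$.
\item[(c)] Suppose that, before standardization, $A$ is block triangular, so that a subvector is itself such an autoregression, with standardized density $f_1$. Then $\|f\|\le\|f_1\|+\sum P_\lambda$, where the sum is over the remaining eigenvalues.
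\end{enumerate}
\end{lem}
\begin{proof}
(a) We have $\E x_{t+k}x_t'=A^k$ for $k\ge0$. Therefore
\[
\tr f(\theta)=\sum_l\operatorname{Re}\Big\{1+2\sum_{k\ge1}\lambda_l^ke^{-\mathrm ik\theta}\Big\}=\sum_lP_{\lambda_l}(\theta).
\]
The covariance of the stacked rows of $X$ is block Toeplitz with symbol $f$, which gives the other claims.

(b) Since $AA'\preceq I$, the sequence $\|A^kb\|$ is nonincreasing for every real vector $b$. By Parseval's identity,
\[
(k+1)\|A^kb\|^2\le\sum_{l\ge0}\|A^lb\|^2\le\int\|fb\|^2\le\kappa\int b'fb=\kappa\|b\|^2 .
\]
Thus $\|A^k\|\le1/2$ for $k\ge4\kappa$. Submultiplicativity and $\kappa\ge1$ finish the proof.

(c) Two standardizations differ by an orthogonal matrix, so we may take $f_1$ to be the leading block of $f$. The norm of a positive semidefinite matrix is at most the sum of the norms of its two diagonal blocks. The second block has norm at most its trace, $\tr f-\tr f_1$. Now apply (a).
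\end{proof}

\begin{lem}\label{lem:sv}
Let $Z$ be a centered Gaussian matrix with both dimensions $O(T)$. Suppose that $\|\E Z'Z\|+\|\E ZZ'\|\lesssim T$ and $\Cov(\operatorname{vec}Z)\preceq\sqrt TI$. Then $\|Z\|\lesssim\sqrt T$ w.o.p. If also $\E Z'Z\succeq aTI$ and $\E ZZ'\preceq bTI$ for constants $a>b$, then w.o.p.\ $\|Zw\|\ge\{\sqrt a-\sqrt b-o(1)\}\sqrt T\|w\|$ for all $w$.
\end{lem}
\begin{proof}
We use the theorem on concentration of the spectrum in Bandeira et al.\ (2023, Section 2.1). Let $\mathsf H=\mathsf A_0+\sum_rg_r\mathsf A_r$, with self-adjoint $n\times n$ coefficients and independent standard Gaussian $g_r$. Let $\mathsf H_{\rm free}=\mathsf A_0\otimes1+\sum_r\mathsf A_r\otimes s_r$, where $(s_r)$ is a free semicircular family. Put $\mathsf s^2=\|\sum_{r\ge1}\mathsf A_r^2\|$ and $\mathsf v^2=\|\Cov(\operatorname{vec}\mathsf H)\|$. The theorem implies that, with probability at least $1-e^{-t^2}$, the spectrum of $\mathsf H$ lies within a universal multiple of $(\mathsf{vs})^{1/2}(\log n)^{3/4}+\mathsf vt$ of the spectrum of $\mathsf H_{\rm free}$.

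Write $Z/\sqrt T=\sum_rg_rZ_r$, and apply this to
\[
\mathsf H=\begin{pmatrix}I&Z/\sqrt T\\Z'/\sqrt T&0\end{pmatrix}.
\]
Here $\mathsf s\lesssim1$ and $\mathsf v^2\le2T^{-1/2}$. With $t=T^{1/8}$, the distance is $o(1)$ w.o.p.

Realize $s_r=l_r+l_r^*$ with Fock space creation operators, which satisfy $l_r^*l_{r'}=1\{r=r'\}$. The off-diagonal block of $\mathsf H_{\rm free}$ is $Z_{\rm free}=\mathsf a+\mathsf b$, where $\mathsf a=\sum_rZ_r\otimes l_r$ and $\mathsf b=\sum_rZ_r\otimes l_r^*$. These satisfy $\mathsf a^*\mathsf a=(\E Z'Z/T)\otimes1$ and $\mathsf b\mathsf b^*=(\E ZZ'/T)\otimes1$. So $\|\mathsf H_{\rm free}\|\lesssim1$, which gives the first claim.

Under the further assumptions, $Z_{\rm free}^*Z_{\rm free}\succeq s^2$ with $s=\sqrt a-\sqrt b$. A Schur complement shows that $x<1$ belongs to the spectrum of $\mathsf H_{\rm free}$ only if $x^2-x$ belongs to that of $Z_{\rm free}^*Z_{\rm free}$. Thus $\mathsf H_{\rm free}$ has no spectrum in $((1-\sqrt{1+4s^2})/2,\,1)$. Each eigenvalue $y$ of $Z'Z/T$ produces the eigenvalue $(1-\sqrt{1+4y})/2\le0$ of $\mathsf H$. Hence $y\ge s^2-o(1)$.
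\end{proof}

The next lemma is the bound on crossing terms of Bandeira et al.\ (2023). We include its short proof.

\begin{lem}\label{lem:cross}
If symmetric matrices $H_r$ satisfy \eqref{param}, then
\[
\Big\|\sum_{r,l}H_rZ_1H_lZ_2H_rZ_3H_l\Big\|\le2\ep\|Z_1\|\|Z_2\|\|Z_3\|.
\]
\end{lem}
\begin{proof}
Let each $Z_k$ have norm one, let $x,y$ be unit vectors, and put $N_k=\sum_lH_lye_k'H_l$. By Cauchy--Schwarz and $\sum_r\|H_rx\|^2\le1$, the square of the bilinear form at $(x,y)$ is at most
\[
\sum_r\Big\|\sum_lH_lZ_2H_rZ_3H_ly\Big\|^2=\sum_{k,r}\{\tr(H_rZ_3N_kZ_2)\}^2\le2\ep\sum_k\|N_k\|_\F^2 .
\]
The last sum equals $\sum_{l,l'}\tr(H_lH_{l'})\,y'H_lH_{l'}y$. By \eqref{param}, the Gram matrix $(\tr H_lH_{l'})$ has norm at most $2\ep$, and the Gram matrix $(y'H_lH_{l'}y)$ has trace at most one. So this sum is at most $2\ep$.
\end{proof}

\begin{lem}\label{lem:mean}
Under Conditions \ref{c1}--\ref{c3}, $\bE M=I+O(\ep)$ and $\bE G=I+O(\ep)$. For every nonrandom $T\times T$ matrix $Z$ with $\|Z\|\le1$,
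\[
\bE[MZM]=\cK(Z)+O(\ep),\qquad\bE[V'ZV]=\cS(\cK(Z))+O(\ep).
\]
\end{lem}
\begin{proof}
For small real $s$, let $R_s$ be $R$ with $B_*+sZ$ in place of $B_*$. Put $\bar R_s=\bE R_s$ and $\mathcal R(\cdot)=\sum_rH_r(\cdot)H_r$. Since $\partial R_s/\partial g_r=-R_sH_rR_s$, integration by parts gives, up to a negligible error,
\begin{align*}
I&=\{\diag(B_*+sZ,0)-\mathcal R(\bar R_s)\}\bar R_s-\Delta_s,\\
\Delta_s&=\bE[\mathcal R(R_s)R_s]-\mathcal R(\bar R_s)\bar R_s .
\end{align*}
For Lipschitz $\xi,\zeta$, the Gaussian covariance formula states that
\[
\Cov(\xi,\zeta)=\int_0^1\sum_l\E[\partial_l\xi(g)\,\partial_l\zeta(g^{(w)})]\,\mathrm dw,
\]
where $g^{(w)}=wg+\sqrt{1-w^2}\,\tilde g$ and $\tilde g$ is an independent copy of $g$. Apply it to the entries of $\chi R_s$. Up to a negligible error, $\Delta_s$ is then an average of
\[
\chi\tilde\chi\sum_{r,l}H_rR_sH_lR_sH_r\tilde R_sH_l\tilde R_s,
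\]
where a tilde denotes evaluation at $g^{(w)}$. Lemma \ref{lem:cross} gives $\Delta_s=O(\ep)$. Differentiating in $s$ replaces one resolvent by another bounded matrix, so the derivative at $s=0$ is also $O(\ep)$. The negligible errors have negligible derivatives.

The symmetry $g\mapsto-g$ shows that $\bar R_s=\diag(\bar M_s,-\bar G_s)$ is block diagonal. Hence $\mathcal R(\bar R_s)=\diag(-\cT(\bar G_s),\cS(\bar M_s))$. We obtain
\begin{equation}\label{dyson}
\{B_*+sZ+\cT(\bar G_s)\}\bar M_s=I+O(\ep),\qquad\cS(\bar M_s)\bar G_s=I+O(\ep),
\end{equation}
and these equations may be differentiated at $s=0$.

Set $s=0$ and drop the subscript. Since $B_*=I-\cT(I)$, equation \eqref{dyson} gives
\[
\bar G^{-1}=\cS\big(\{I+\cT(\bar G-I)\}^{-1}\big)+O(\ep).
\]
Recall that the eigenvalues of $\bar G$ are of order one. If the largest is $1+x$ with $x>0$, monotonicity gives $(1+x)^{-1}\ge(1+\bar\tau x)^{-1}-O(\ep)$. If the smallest is $1-x$ with $x>0$, it gives $(1-x)^{-1}\le(1-\bar\tau x)^{-1}+O(\ep)$. In both cases $(1-\bar\tau)x\lesssim\ep$. Thus $\bar G=I+O(\ep)$, and then $\bar M=I+O(\ep)$.

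At $s=0$, the derivatives of $\bar M_s$ and $\bar G_s$ are $-K_1$ and $K_2$, where $K_1=\bE[MZM]$ and $K_2=\bE[V'ZV]$. Both are bounded. Differentiating \eqref{dyson} gives
\[
K_1=Z+\cT(K_2)+O(\ep),\qquad K_2=\cS(K_1)+O(\ep).
\]
Since $\Psi$ contracts the operator norm by the factor $\bar\tau$, the result follows.
\end{proof}

\begin{lem}\label{lem:fluct}
Under Conditions \ref{c1}--\ref{c3}, the following hold uniformly in $|k|<T$.
\begin{enumerate}
\item[(a)] $\tr(MS_k)=T1\{k=0\}+O_\prec(\kappa)$. Moreover, w.o.p.\ $\tr(MD'MD)\ge T\|d\|^2/2$ for all $D=\sum_{|l|\le J}d_lS_l$.
\item[(b)] $h(S_k)=\tr(MS_kMC)/T+O_\prec(T^{-1/4})$ and $u'Mu/T=1+O_\prec(T^{-1/4})$.
\item[(c)] $\|v\|^2+\tr(MCMC)/T=\nu+O_\prec(T^{-1/4})$.
\item[(d)] $\dv v\prec T^{-1/6}$ and $v'\nabla F=\nu+O_\prec(T^{-3/20})$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Concentration.} Consider a product of a fixed number of blocks of $R$ and of bounded nonrandom matrices. On the support of $\chi$, \eqref{param} shows that the gradient in $g$ of its trace has norm $O(\sqrt{\ep T})=O(\sqrt\kappa)$. For a bilinear form of the product between nonrandom unit vectors or $u/\sqrt T$, the gradient has norm $O(\sqrt\ep)$. For Gaussian $g$ and $r\ge2$, the $L^r$ norm of $\xi-\E\xi$ is $\lesssim\sqrt r$ times that of the gradient of $\xi$ (Pisier, 1986). Apply this to $\chi$ times each quantity, with $r$ a large constant. It follows that traces are within $O_\prec(\sqrt\kappa)$, and bilinear forms within $O_\prec(\sqrt\ep)$, of their $\bE$-means.

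With Lemma \ref{lem:mean}, this proves the first part of (a), and also
\begin{equation}\label{conc}
\begin{gathered}
\tr(MS_kMS_l)=\tr\{S_k\cK(S_l)\}+O_\prec(\kappa),\qquad\alpha_k'Ga=c_k+O_\prec(\sqrt\ep\,\|\alpha_k\|),\\
\|v\|^2=a'\cS(\cK(I))a+O_\prec(\sqrt\ep).
\end{gathered}
\end{equation}
Part (c) follows, since $(\sum_k|c_k|)^2\kappa/T\lesssim J\kappa/T$. The map $\Psi$ is positive semidefinite in the Frobenius inner product, because $\cT$ is the adjoint of $\cS$. Hence
\[
\tr\{D'\cK(D)\}\ge\|D\|_\F^2\ge(T-J)\|d\|^2 .
\]
The error from \eqref{conc} is $O_\prec(J\kappa)\|d\|^2$, which completes (a).

\emph{Derivatives.} By \eqref{decomp}, $\partial_tX:=\partial X/\partial u_t=\sum_{k\ge1}S_ke_t\alpha_k'$. The resolvent identity gives
\begin{align*}
\partial_tM&=-T^{-1/2}\{M(\partial_tX)V'+V(\partial_tX)'M\},\\
\partial_tV&=T^{-1/2}\{M(\partial_tX)G-V(\partial_tX)'V\}.
\end{align*}
The Jacobian of $v$ with respect to $u$ is therefore
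\begin{equation}\label{jac}
\nabla v=T^{-1/2}\sum_{k\ge1}\{(\alpha_k'Ga)MS_k-V\alpha_kv'S_k\}.
\end{equation}
Using (a) and $\sum_k\|\alpha_k\|\lesssim\kappa$, we also have, for any possibly random vector $w$,
\begin{equation}\label{divM}
\sum_te_t'(\partial_tM)w=-\frac1{\sqrt T}\sum_{k\ge1}\{\tr(MS_k)\alpha_k'V'w+\alpha_k'V'S_k'Mw\}\prec\frac{\kappa^2\|w\|}{\sqrt T}.
\end{equation}

\emph{Proof of (b).} For nonrandom $Z$ with $\|Z\|\le1$, integration by parts with \eqref{jac} and \eqref{divM} gives
\[
\bE h(Z)=\frac1T\sum_{k\ge1}\bE[(\alpha_k'Ga)\tr(MZMS_k)]+O_\prec(\kappa^2/T).
\]
By \eqref{conc}, replacing $\alpha_k'Ga$ by $c_k$ costs $O_\prec(\kappa\sqrt\ep)=O_\prec(T^{-1/4})$. Concentration now proves the first claim. Similarly, \eqref{divM} with $w=u$ gives $\bE[u'Mu]=\bE\tr M+O_\prec(\kappa^2)$, and the second claim follows.

\emph{Proof of (d).} Taking the trace in \eqref{jac} and using (a) gives $\dv v\prec\kappa^2/\sqrt T=T^{-1/6}$. This holds for every nonrandom unit vector $a$. So $\bE[u'Va]=O(1)$, and $u'Va\prec\sqrt\kappa$ by concentration. In particular, $u'V\alpha_k\prec\sqrt\kappa\|\alpha_k\|$. Finally, \eqref{jac} gives
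\[
v'\nabla F=\|v\|^2+u'(\nabla v)v=\|v\|^2+\sum_{k\ge1}(\alpha_k'Ga)h(S_k)-\frac1{\sqrt T}\sum_{k\ge1}(u'V\alpha_k)(v'S_kv).
\]
The last term is $O_\prec(\kappa^{3/2}/\sqrt T)=O_\prec(T^{-1/4})$. By \eqref{conc}, (b) and $\sum_k|c_k|\lesssim\sqrt J$, the middle term equals $\tr(MCMC)/T+O_\prec(T^{-3/20})$. Part (c) completes the proof.
\end{proof}

\end{document}
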